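\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\title[The Castelnuovo--de Franchis inequality]{On the Castelnuovo--de Franchis inequality in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\newcommand{\br}{\mathbf r}
\newcommand{\bu}{\mathbf u}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We attach slopes to the holomorphic one-forms on a compact K\"ahler manifold and prove that $h^{k,0}$ is at least their $k$-th elementary symmetric function. This is a sharp Castelnuovo--de Franchis inequality in every dimension. For manifolds of maximal Albanese dimension, we also bound $h^{k,0}/p_g$ from above. We deduce the sharp lower bound for $\chi(\omega_X)$ when the slopes are large, and we characterize products of curves as the extremal case.
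\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $q$, $p_g$, and $h^{k,0}$ for the irregularity, the geometric genus, and the Hodge numbers of a compact K\"ahler manifold $X$. The following inequality is classical.

\begin{thm}[Castelnuovo and de Franchis]\label{thm-cdf}
If $X$ is a surface with no fibration onto a curve of genus at least two, then $p_g\geq 2q-3$.
\end{thm}

Beauville \cite{beauville} showed that surfaces of general type satisfy $p_g\geq 2q-4$, and that those attaining equality are birational to products of curves. For quasi-projective surfaces, see \cite{pt}.

An {\em irregular fibration} is a surjective morphism $X\to Y$ with connected fibers such that $0<\dim Y<\dim X$ and a smooth model of $Y$ has maximal Albanese dimension. Theorem \ref{thm-cdf} has two well-known extensions.

\begin{thm}[{Catanese \cite{catanese}, Pareschi and Popa \cite{pp}}]\label{thm-known}
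Let $X$ be a compact K\"ahler manifold of dimension $n$ with $q>0$ and with no irregular fibration. Then
$$
p_g\geq n(q-n)+1\quad\text{and}\quad \chi(\omega_X)\geq q-n.
$$
\end{thm}

Lazarsfeld and Popa \cite{lp} found further inequalities by the BGG correspondence, such as $h^{2,0}\geq 4q-10$ for threefolds with no irregular fibration. For fixed $n$, these bounds grow linearly in $q$. On the other hand, the $n$-th symmetric product of a curve has $p_g=\binom qn$. This gap leaves the following problem.

\begin{prob}\label{prob}
Find the sharp lower bounds for $h^{k,0}$ and $\chi(\omega_X)$ in terms of the holomorphic one-forms on $X$, and determine the extremal manifolds.
\end{prob}

Our answer uses the following invariants, which take fibrations into account.

\begin{defn}[Slopes]\label{def-slopes}
For a subspace $W\subset H^0(X,\Omega^1_X)$, let $\rk W$ be the generic rank of $W\otimes\mathcal O_X\to\Omega^1_X$. Let $V\subset H^0(X,\Omega^1_X)$ be a subspace of rank $d\geq1$. Let $\varphi$ be the smallest concave function on $[0,d]$ with $\dim W\leq\varphi(\rk W)$ for every $W\subset V$. The {\em slopes} of $V$ are the numbers $\mu_i=\varphi(i)-\varphi(i-1)$. They satisfy
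$$
\mu_1\geq\cdots\geq\mu_d\geq1\quad\text{and}\quad\mu_1+\cdots+\mu_d=\dim V.
$$
The {\em slopes of $X$} are those of $H^0(X,\Omega^1_X)$. In that case $d$ is the Albanese dimension of $X$.
\end{defn}

The slopes of a product of curves of positive genus are the genera of its factors. If $X$ has no irregular fibration, then all the slopes equal $q/n$. We denote the $k$-th elementary symmetric function by $e_k$.

\begin{thm}[see Theorem \ref{thm-lower}]\label{main-lower}
Let $X$ be a compact K\"ahler manifold with slopes $\mu_1,\ldots,\mu_d$. Then the wedge map $\bigwedge^kH^0(X,\Omega^1_X)\to H^0(X,\Omega^k_X)$ has rank at least $e_k(\mu_1,\ldots,\mu_d)$ for every $k$. In particular,
$$
h^{k,0}\geq e_k(\mu_1,\ldots,\mu_d).
$$
\end{thm}

\begin{thm}[see Theorem \ref{thm-upper}]\label{main-upper}
Let $X$ be a compact K\"ahler manifold of dimension $n$ and of maximal Albanese dimension. Then
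$$
h^{k,0}\leq\frac{e_k(\mu_1,\ldots,\mu_n)}{\mu_1\cdots\mu_n}\,p_g
$$
for every $k$.
\end{thm}

Both inequalities are equalities, for all $k$, on every product of curves of positive genus. The next theorem is a converse in the spirit of Beauville's result.

\begin{thm}[see Theorem \ref{thm-extremal}]\label{main-extremal}
In Theorem \ref{main-upper}, assume that $\mu_n>1$. Then $p_g=\mu_1\cdots\mu_n$ holds if and only if $X$ is bimeromorphic to a product of curves.
\end{thm}

The two-sided estimates control the alternating sum $\chi(\omega_X)$.

\begin{thm}\label{main-chi}
In Theorem \ref{main-upper}, assume that $\sum_i1/\mu_i\leq7/8$. Then
$$
\chi(\omega_X)\geq(\mu_1-1)\cdots(\mu_n-1),
$$
with equality if and only if $X$ is bimeromorphic to a product of curves.
\end{thm}

In the setting of Theorem \ref{thm-known}, we obtain:

\begin{cor}\label{main-cor}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ with $q>n$ and with no irregular fibration. Then
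$$
h^{k,0}\geq\binom nk\left(\frac qn\right)^k\quad\text{for every }k,\qquad p_g>\left(\frac qn\right)^n.
$$
If $7q\geq8n^2$ or $n\leq3$, then we also have
$$
\chi(\omega_X)\geq\left(\frac qn-1\right)^n.
$$
\end{cor}

Thus the bound for $h^{k,0}$ asked for in Problem \ref{prob} holds with no hypothesis on $X$. For $\chi(\omega_X)$ we need the slopes to be large, and we do not know whether the inequality of Theorem \ref{main-chi} holds for all slopes.

\medskip

Here is the argument for $p_g\geq(q/n)^n$ when $X$ has no irregular fibration. An inner product on $V=H^0(X,\Omega^1_X)$ gives a semipositive form $\Theta=\sqrt{-1}\sum\eta_a\wedge\overline\eta_a$, where $\{\eta_a\}$ is an orthonormal basis. We choose the inner product so that $\int\sqrt{-1}\,\eta\wedge\overline\eta\wedge\Theta^{n-1}$ is the same for all unit vectors $\eta$. For a general point $y$, let $\eta_1,\ldots,\eta_n$ be an orthonormal basis of the orthogonal complement of the forms vanishing at $y$. We put $\Theta_y=\sqrt{-1}\sum_{a\leq n}\eta_a\wedge\overline\eta_a$. Then $\int\Theta_y\wedge\Theta^{n-1}=(n/q)\int\Theta^n$, and the Khovanskii--Teissier inequality gives
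$$
\int_X\Theta_y^n\leq\left(\frac nq\right)^n\int_X\Theta^n.
$$
However, $\Theta_y^n=\Theta^n$ at $y$. So the canonical form $\eta_1\wedge\cdots\wedge\eta_n$ is large at $y$ and has small $L^2$ norm. This bounds the Bergman kernel of $\omega_X$ from below, and the integral of that kernel is $p_g$.

Several ingredients come from earlier work. The inner product is chosen as in Kempf--Ness \cite{kn} and in Donaldson's theory of balanced metrics \cite{donaldson}. Rescaling a matrix and then bounding its rank by traces is the method of \cite{bdwy} and \cite{dsw} for Sylvester--Gallai problems. Rescaling is combined with the Alexandrov--Fenchel inequality in \cite{gurvits}. The Monge--Amp\`ere argument for Lemma \ref{lem-wedge} is that of Popovici \cite{popovici} (see also \cite{lx}).

\medskip

The paper is arranged as follows. Section \ref{sec2} fixes notation and recalls the results that we quote. Section \ref{sec3} contains two inequalities for intersection numbers and a lemma on slopes. In Section \ref{sec4}, we construct balanced flags and prove the basic estimate for them. Sections \ref{sec5} and \ref{sec6} give the lower and upper bounds, and Section \ref{sec7} treats the extremal case. In Section \ref{sec8}, we deduce the theorems above and apply them to subvarieties of simple tori.

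All manifolds are complex and connected. Throughout, $X$ is a compact K\"ahler manifold of dimension $n$, and $\kappa$ is a fixed K\"ahler form on it.

\section{Preliminary}\label{sec2}

\begin{defn}[Notation for forms]
For a $(1,1)$-form $\theta$, we put $\theta^{[k]}=\theta^k/k!$. For a $(k,0)$-form $\alpha$, we put
$$
\{\alpha\}=(\sqrt{-1})^{k^2}\alpha\wedge\overline\alpha.
$$
Then $\{\alpha\}\wedge\{\beta\}=\{\alpha\wedge\beta\}$. If $\theta$ is a K\"ahler form, then $\{\alpha\}\wedge\theta^{[n-k]}=|\alpha|^2_\theta\,\theta^{[n]}$. Holomorphic forms on $X$ are closed, so $\{\alpha\}$ is closed when $\alpha$ is holomorphic.
\end{defn}

The inequalities of this paper rest on the next two theorems.

\begin{thm}[{Mixed Hodge index theorem, \cite{gromov} and \cite{dn}}]\label{thm-hodge}
Let $n\geq 2$ and let $\theta_1,\ldots,\theta_{n-2}$ be K\"ahler forms. Then the quadratic form
$$
Q(a,a')=\int_Xa\wedge a'\wedge\theta_1\wedge\cdots\wedge\theta_{n-2}
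$$
on $H^{1,1}(X,\mathbb R)$ has exactly one positive eigenvalue.
\end{thm}

\begin{thm}[{Yau \cite{yau}}]\label{thm-yau}
Let $\theta$ be a K\"ahler form. Every smooth positive volume form of total mass $\int_X\theta^{[n]}$ equals $(\theta')^{[n]}$ for a K\"ahler form $\theta'$ cohomologous to $\theta$.
\end{thm}

For the extremal case and the applications, we use the following facts. A fibration always has connected fibers.

\begin{thm}\label{thm-fibrations}
\leavevmode
\begin{itemize}
\item[(i)] {\em (\cite[Section 1]{catanese}, see also \cite{ran}).} Let $U\subset H^0(X,\Omega^1_X)$ have dimension $k+1$ and rank $k$, and assume that every hyperplane of $U$ has rank $k$. Then $U$ is pulled back by a fibration of $X$ onto a $k$-dimensional normal variety whose smooth models have maximal Albanese dimension. In particular, a subspace of rank one and dimension at least two is pulled back from a curve of genus at least two.
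\item[(ii)] {\em (\cite{fujita}).} If $f\colon X\to C$ is a fibration onto a curve, then $f_*\omega_{X/C}$ is a nef locally free sheaf.
\item[(iii)] {\em (\cite{beauville}).} Let $Y\to C$ be a fibration of a smooth projective surface whose general fiber $F$ has genus at least two. Then $q(Y)\leq g(C)+g(F)$. If equality holds, then $Y$ is birational over $C$ to $C\times F$.
\end{itemize}
\end{thm}

\section{Preliminary lemmas}\label{sec3}

We first extend Theorem \ref{thm-hodge} to semipositive forms.

\begin{lem}\label{lem-hodge}
Let $\theta_1,\ldots,\theta_{n-2}$ be closed semipositive $(1,1)$-forms, and define $Q$ as in Theorem \ref{thm-hodge}. Let $a,l\in H^{1,1}(X,\mathbb R)$.
\begin{itemize}
\item[(i)] If $Q(l,l)>0$, then $Q(a,a)Q(l,l)\leq Q(a,l)^2$. If moreover $Q(a,l)=Q(a,a)=0$, then $Q(a,\cdot)=0$.
\item[(ii)] If $Q(a,a)=Q(a,l)=Q(l,l)=0$, then $Q(a,\cdot)$ and $Q(l,\cdot)$ are linearly dependent.
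\end{itemize}
\end{lem}

\begin{proof}
Replacing $\theta_i$ with $\theta_i+\varepsilon\kappa$ and letting $\varepsilon\to0$, we see that $Q$ has at most one positive eigenvalue. If $Q(l,l)>0$, then $Q$ is negative semidefinite on $l^\perp$, which gives (i). If (ii) failed, then the nondegenerate quotient of $Q$ would contain a totally isotropic plane. It would then have two positive eigenvalues.
\end{proof}

The second inequality compares the norm of a product with the norms of its factors.

\begin{lem}\label{lem-wedge}
Let $\alpha\in H^0(X,\Omega^k_X)$ and $\beta\in H^0(X,\Omega^{n-k}_X)$. Let $\theta$ be a closed semipositive $(1,1)$-form. Then
$$
\int_X\theta^{[n]}\cdot\int_X\{\alpha\wedge\beta\}\leq\int_X\{\alpha\}\wedge\theta^{[n-k]}\cdot\int_X\{\beta\}\wedge\theta^{[k]}.
$$
\end{lem}

\begin{proof}
We may assume that $\alpha\wedge\beta\neq0$ and, by continuity, that $\theta$ is K\"ahler. We write $\{\alpha\wedge\beta\}=u\,\theta^{[n]}$, and put $v=\int\theta^{[n]}$ and $I=\int u\,\theta^{[n]}$. For $\varepsilon>0$, Theorem \ref{thm-yau} gives a K\"ahler form $\theta'$ in the class of $\theta$ with
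$$
(\theta')^{[n]}=c\,(u+\varepsilon)\,\theta^{[n]},\qquad c=\frac v{I+\varepsilon v}.
$$
The right-hand side $R$ of the inequality is unchanged if we replace $\theta$ with $\theta'$. Since the degrees of $\alpha$ and $\beta$ are complementary, $|\alpha\wedge\beta|_{\theta'}\leq|\alpha|_{\theta'}|\beta|_{\theta'}$ at every point. By the Cauchy--Schwarz inequality,
$$
\sqrt R\geq\int_X|\alpha\wedge\beta|_{\theta'}\,(\theta')^{[n]}=\int_X\sqrt{c\,u(u+\varepsilon)}\;\theta^{[n]}\geq\sqrt c\;I.
$$
Letting $\varepsilon\to0$, we get $R\geq vI$.
\end{proof}

Next we compute the slopes by a filtration of Harder--Narasimhan type. For a chain $0=W_0\subset\cdots\subset W_m=V$ with strictly increasing ranks, we put
$$
r_b=\rk W_b-\rk W_{b-1},\qquad N_b=\dim W_b/W_{b-1},\qquad\lambda_b=N_b/r_b.
$$
We consider the condition
\begin{equation}\label{eq-stable}
\dim W/W_{b-1}<\lambda_b\,(\rk W-\rk W_{b-1})\quad\text{whenever }W_{b-1}\subsetneq W\subsetneq W_b.
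\end{equation}

\begin{lem}\label{lem-chain}
Every nonzero subspace $V\subset H^0(X,\Omega^1_X)$ has a chain satisfying \eqref{eq-stable} with $\lambda_1\geq\cdots\geq\lambda_m$. For any such chain, the slopes of $V$ are the numbers $\lambda_b$, each repeated $r_b$ times.
\end{lem}

\begin{proof}
We call $W\subset V$ saturated if every larger subspace of $V$ has larger rank. The zero subspace is saturated. Given a saturated $W_{b-1}\neq V$, we maximize
$$
\frac{\dim W/W_{b-1}}{\rk W-\rk W_{b-1}}
$$
over all $W\supsetneq W_{b-1}$, and let $W_b$ be a maximizer of least dimension. Then $W_b$ is saturated and \eqref{eq-stable} holds. Comparing $W_b$ with $W_{b+1}$, we get $\lambda_{b+1}\leq\lambda_b$.

For the second assertion, let $\psi$ be the piecewise linear function with vertices $(\rk W_b,\dim W_b)$. It is increasing and concave, and $\psi\leq\varphi$. For $W\subset V$, we put
$$
\rho_b=\rk\bigl((W\cap W_b)+W_{b-1}\bigr)-\rk W_{b-1}.
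$$
Then $0\leq\rho_b\leq r_b$ and $\rho_b\leq\rk(W\cap W_b)-\rk(W\cap W_{b-1})$. So $\sum\rho_b\leq\rk W$. By \eqref{eq-stable}, we have $\dim W\leq\sum\lambda_b\rho_b\leq\psi(\rk W)$. Hence $\psi=\varphi$.
\end{proof}

\begin{ex}\label{ex-product}
Let $X=C_1\times\cdots\times C_n$, where the $C_i$ are curves of genera $g_1\geq\cdots\geq g_n\geq1$. The chain $W_b=\bigoplus_{i\leq b}H^0(C_i,\omega_{C_i})$ shows that $\mu_i=g_i$. By the K\"unneth formula, $h^{k,0}=e_k(g_1,\ldots,g_n)$ and $\chi(\omega_X)=\prod(g_i-1)$.
\end{ex}

\section{Balanced flags}\label{sec4}

Let $V_1,\ldots,V_m$ be subspaces of $H^0(X,\Omega^1_X)$ whose sum is direct, each with a Hermitian inner product. We put $W_b=V_1\oplus\cdots\oplus V_b$ and $V=W_m$. We call these data a {\em flag of rank} $d=\rk V$ if the ranks of the $W_b$ are strictly increasing. We keep the notation $r_b$, $N_b$, and $\lambda_b$ of Section \ref{sec3}.

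Let $X^\circ$ be the Zariski open set on which every $W_b$ has its generic rank. For $x\in X^\circ$, let $S_{b,x}$ be the image of $W_b$ in the cotangent space at $x$. We put
$$
K_{b,x}=\ker\left(V_b\to S_{b,x}/S_{b-1,x}\right),\qquad T_{b,x}=K_{b,x}^\perp\subset V_b.
$$
Let $P_{b,x}\in\End V_b$ be the orthogonal projection onto $T_{b,x}$. It has rank $r_b$ and depends continuously on $x$. Evaluation at $x$ identifies $\bigoplus_{c\leq b}T_{c,x}$ with $S_{b,x}$.

For $A\in\End V_b$ and an orthonormal basis $\{\eta_a\}$ of $V_b$, we put
$$
\Phi(A)=\sqrt{-1}\sum_a(A\eta_a)\wedge\overline\eta_a,\qquad\Theta_b=\Phi(\Id_{V_b}).
$$
The closed $(1,1)$-form $\Phi(A)$ is independent of the basis and is $\mathbb C$-linear in $A$. It is semipositive when $A$ is. We also put
$$
\nu=\Theta_1^{[r_1]}\wedge\cdots\wedge\Theta_m^{[r_m]}\wedge\kappa^{[n-d]}.
$$
This volume form is positive on $X^\circ$.

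A {\em type} is a vector $\bk=(k_1,\ldots,k_m)$ of integers with $0\leq k_b\leq r_b$. We write
$$
\br=(r_1,\ldots,r_m),\qquad|\bk|=\sum_bk_b,\qquad c(\bk)=\prod_b\binom{r_b}{k_b},\qquad\lambda^{\bk}=\prod_b\lambda_b^{k_b}.
$$

\begin{lem}\label{lem-pointwise}
Let $A_b\in\End V_b$ and let $\bk$ be a type. At every $x\in X^\circ$, we have
$$
\bigwedge_b\left(\Phi(A_b)^{[k_b]}\wedge\Theta_b^{[r_b-k_b]}\right)\wedge\kappa^{[n-d]}=\prod_b\tr\left(\textstyle\bigwedge^{k_b}(P_{b,x}A_b)\right)\cdot\nu.
$$
\end{lem}

\begin{proof}
We use orthonormal bases adapted to $V_b=T_{b,x}\oplus K_{b,x}$. By induction on $b$, the form $\bigwedge_{c<b}\Phi(A_c)^{[r_c]}$ is a multiple of $\{\sigma\}$, where $\sigma$ generates $\det S_{b-1,x}$. After multiplying by it, we may compute $\Phi(A_b)$ modulo $S_{b-1,x}$ and its conjugate. Then only the compression $P_{b,x}A_b|_{T_{b,x}}$ contributes, and the $r_b$-th divided power gives its determinant. This proves the case $\bk=\br$. For the general case, we replace $A_b$ with $\Id+t_bA_b$ and compare the coefficients of $\prod t_b^{k_b}$.
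\end{proof}

\begin{defn}[Balanced flag]
A flag is {\em balanced} if $\int_X\nu=1$ and
$$
\int_{X^\circ}P_{b,x}\,\nu(x)=\frac1{\lambda_b}\Id_{V_b}\quad\text{for every }b.
$$
We do not require the numbers $\lambda_b$ to be decreasing.
\end{defn}

\begin{lem}\label{lem-balanced}
Every chain satisfying \eqref{eq-stable} comes from a balanced flag.
\end{lem}

\begin{proof}
We choose complements $V_b$ of $W_{b-1}$ in $W_b$ and arbitrary inner products on them. For positive definite $A_b\in\End V_b$ with $\det A_b=1$, we put
$$
p(A_1,\ldots,A_m)=\int_X\bigwedge_b\Phi(A_b)^{[r_b]}\wedge\kappa^{[n-d]}.
$$
\setcounter{step}{0}
\begin{step}
We show that $p$ attains its minimum.

Let $\eta_{b,1},\ldots,\eta_{b,N_b}$ be an orthonormal eigenbasis of $A_b$, with eigenvalues $a_{b,1}\geq\cdots\geq a_{b,N_b}$. Let $I=(I_b)$ run over the collections of subsets $I_b\subset\{1,\ldots,N_b\}$ of size $r_b$. We denote by $a_I$ and $\eta_I$ the corresponding product and wedge product. Then
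$$
p=\sum_Ia_I\int_X\{\eta_I\}\wedge\kappa^{[n-d]}.
$$
We put $\rho_{b,i}=\#(I_b\cap\{1,\ldots,i\})$. We call $I$ admissible if
$$
\rho_{b,i}-\frac{i\,r_b}{N_b}\geq\frac1{N_b}\quad\text{for all }b\text{ and }0<i<N_b.
$$
For any orthonormal bases, let $I_b$ be the set of indices $i$ at which the rank of $W_{b-1}+\langle\eta_{b,1},\ldots,\eta_{b,i}\rangle$ jumps. Then $\eta_I\neq0$, and $I$ is admissible by \eqref{eq-stable}. The space of orthonormal bases is compact. So there is $\delta>0$, independent of the bases, such that $\int\{\eta_I\}\wedge\kappa^{[n-d]}\geq\delta$ for some admissible $I$.

Since $\sum_i\log a_{b,i}=0$, summation by parts gives
$$
\sum_{i\in I_b}\log a_{b,i}=\sum_{0<i<N_b}\left(\rho_{b,i}-\frac{i\,r_b}{N_b}\right)\log\frac{a_{b,i}}{a_{b,i+1}}\geq\frac1{N_b}\log\frac{a_{b,1}}{a_{b,N_b}}
$$
for admissible $I$. Therefore $p\geq\delta\prod_b(a_{b,1}/a_{b,N_b})^{1/N_b}$, and the sublevel sets of $p$ are compact.
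\end{step}
\begin{step}
We take a minimizer and declare the bases $\{\sqrt{a_{b,i}}\,\eta_{b,i}\}$ to be orthonormal. This change of basis has determinant one, so the minimum is now attained at $A_b=\Id$. By Lemma \ref{lem-pointwise}, the vanishing of the first variation means that $\int\tr(P_{b,x}B)\,\nu=0$ for every traceless Hermitian $B$. Hence $\int P_{b,x}\,\nu$ is a scalar. We rescale one inner product so that $\int\nu=1$, which does not change the projections. Taking traces, we find that the scalar is $r_b/N_b$.
\end{step}
The resulting flag is balanced.
\end{proof}

The following estimate is used in each of the next three sections. We denote the $b$-th unit vector of $\mathbb Z^m$ by $\bu_b$.

\begin{lem}\label{lem-key}
We fix a balanced flag and semipositive $A_b\in\End V_b$. For each type $\bk$, we define $M(\bk)$ by
$$
c(\bk)M(\bk)=\int_X\bigwedge_b\left(\Phi(A_b)^{[k_b]}\wedge\Theta_b^{[r_b-k_b]}\right)\wedge\kappa^{[n-d]}.
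$$
Then the following hold.
\begin{itemize}
\item[(i)] $M(\bk)=\prod_bM(k_b\bu_b)$.
\item[(ii)] $M(j\bu_b)^{1/j}$ is nonincreasing for $1\leq j\leq r_b$.
\item[(iii)] $M(\bu_b)=\tr A_b/N_b$.
\end{itemize}
In particular, if $M_y$ denotes the function $M$ for $A_b=P_{b,y}$ with $y\in X^\circ$, then
\begin{equation}\label{eq-key}
M_y(\bk)\leq\lambda^{-\bk}.
\end{equation}
\end{lem}

\begin{proof}
By continuity, we may assume that every $A_b$ is positive definite. Then $M(\bk)>0$ and $M(0)=1$. Up to a factor independent of $\bk$, the number $M(\bk)$ is the intersection number of $\prod_b\Phi(A_b)^{k_b}\Theta_b^{r_b-k_b}$ with $\kappa^{n-d}$.

Let $b<c$, $k_b<r_b$, and $k_c<r_c$. We remove one factor $\Theta_b$ and one factor $\Theta_c$ from this product, and define $Q$ by the remaining $n-2$ factors. If we insert two factors taken from $\Phi(A_b)$ and $\Theta_b$, then the product contains $\rk W_b+1$ factors built from $W_b$, so it vanishes. By Lemma \ref{lem-hodge} (ii), $Q(\Phi(A_b),\cdot)$ and $Q(\Theta_b,\cdot)$ are linearly dependent. We evaluate them on $\Phi(A_c)$ and $\Theta_c$, and obtain
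$$
M(\bk+\bu_b+\bu_c)\,M(\bk)=M(\bk+\bu_b)\,M(\bk+\bu_c).
$$
Thus, for every $b$, the ratio $M(\bk+\bu_b)/M(\bk)$ depends only on $k_b$. This gives (i).

By Lemma \ref{lem-hodge} (i) with $a=\Phi(A_b)$ and $l=\Theta_b$, the sequence $M(j\bu_b)$ is log concave. Since $M(0)=1$, we get (ii). Finally, Lemma \ref{lem-pointwise} gives
$$
r_bM(\bu_b)=\int\tr(P_{b,x}A_b)\,\nu=\frac{\tr A_b}{\lambda_b},
$$
which is (iii).
\end{proof}

To separate the types, we fix real numbers $w_1>\cdots>w_m>0$ which are linearly independent over $\mathbb Q$. For $\bj\in\mathbb Z^m_{\geq0}$, we put
$$
w(\bj)=\sum_bw_bj_b,\qquad V^{\bj}=\bigotimes_b\textstyle\bigwedge^{j_b}V_b,\qquad\displaystyle T^{\bj}_x=\bigotimes_b\textstyle\bigwedge^{j_b}T_{b,x}.
$$
Let $P^{\bj}_x=\bigotimes_b\bigwedge^{j_b}P_{b,x}$ be the orthogonal projection of $V^{\bj}$ onto $T^{\bj}_x$. Evaluation at $x\in X^\circ$ gives a decomposition
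\begin{equation}\label{eq-decomp}
\textstyle\bigwedge^kS_{m,x}=\displaystyle\bigoplus_{|\bk|=k}T^{\bk}_x.
\end{equation}
We say that the summand $T^{\bk}_x$ has {\em weight} $w(\bk)$.

\begin{rem}\label{rem-weight}
The value at $x$ of an element of $K_{b,x}$ lies in $\bigoplus_{c<b}T_{c,x}$. Hence, for $v\in V^{\bj}$, the value at $x$ of the holomorphic form defined by $v$ is the sum of $P^{\bj}_xv$ and components of weight greater than $w(\bj)$.
\end{rem}

\section{Lower bounds}\label{sec5}

In this section, we estimate the rank of the wedge map one type at a time.

\begin{thm}\label{thm-lower}
For a balanced flag, the rank of $\bigwedge^kV\to H^0(X,\Omega^k_X)$ is at least
$$
\sum_{|\bk|=k}c(\bk)\lambda^{\bk}.
$$
\end{thm}

\begin{proof}
For each type $\bk$, we consider the semipositive operator
$$
G_{\bk}=\int_{X^\circ}P^{\bk}_x\,\nu(x)\in\End V^{\bk}.
$$
\setcounter{step}{0}
\begin{step}
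Since $P^{\bk}_x$ has rank $c(\bk)$, we have $\tr G_{\bk}=c(\bk)$. By Lemma \ref{lem-pointwise} and \eqref{eq-key},
\begin{equation}\label{eq-trace}
\tr G_{\bk}^2=\iint\tr(P^{\bk}_xP^{\bk}_y)\,\nu(x)\nu(y)=c(\bk)\int M_y(\bk)\,\nu(y)\leq c(\bk)\lambda^{-\bk}.
\end{equation}
The Cauchy--Schwarz inequality for the nonzero eigenvalues gives
\begin{equation}\label{eq-rank}
\rank G_{\bk}\geq\frac{(\tr G_{\bk})^2}{\tr G_{\bk}^2}\geq c(\bk)\lambda^{\bk}.
\end{equation}
\end{step}
\begin{step}
We show that the wedge map is injective on $\bigoplus_{|\bk|=k}(\ker G_{\bk})^\perp$.

Suppose that a nonzero sum $\sum v_{\bk}$ in this space maps to zero. We take the type $\bk$ of least weight with $v_{\bk}\neq0$. By Remark \ref{rem-weight}, the component of weight $w(\bk)$ of the sum at $x$ is $P^{\bk}_xv_{\bk}$. It vanishes for all $x\in X^\circ$. So $G_{\bk}v_{\bk}=0$, which is a contradiction.
\end{step}
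We conclude by summing \eqref{eq-rank} over the types with $|\bk|=k$.
\end{proof}

\section{Upper bounds}\label{sec6}

We now multiply arbitrary holomorphic $k$-forms by one-forms to produce canonical forms.

\begin{thm}\label{thm-upper}
If $X$ has a balanced flag of rank $n$, then
$$
h^{k,0}\leq p_g\sum_{|\bk|=k}c(\bk)\lambda^{\bk-\br}.
$$
\end{thm}

\begin{proof}
Now $S_{m,x}$ is the whole cotangent space. By \eqref{eq-decomp}, a holomorphic $k$-form $\alpha$ has components $\alpha_{\bk}(x)\in T^{\bk}_x$. Let $F_{\bk}\subset H^0(X,\Omega_X^{|\bk|})$ be the space of forms whose components of weight less than $w(\bk)$ vanish on $X^\circ$. We give it the seminorm
$$
\|\alpha\|^2_{\bk}=\int_{X^\circ}|\alpha_{\bk}(x)|^2\,\nu(x).
$$
Let $H_{\bk}$ be the quotient of $F_{\bk}$ by the forms with $\alpha_{\bk}\equiv0$. These are the graded pieces of a filtration, so $h^{k,0}=\sum_{|\bk|=k}\dim H_{\bk}$.
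\setcounter{step}{0}
\begin{step}
We prove that
\begin{equation}\label{eq-product}
\int_X\{\alpha\wedge\beta\}\leq\|\alpha\|^2_{\bk}\,\|\beta\|^2_{\br-\bk}\quad\text{for }\alpha\in F_{\bk}\text{ and }\beta\in F_{\br-\bk}.
\end{equation}

For $\bj\in\mathbb Z^m_{\geq0}$ with $|\bj|=n-k$, we put $\Theta^{[\bj]}=\bigwedge_b\Theta_b^{[j_b]}$. This is the sum of the forms $\{v\}$, where $v$ runs over an orthonormal basis of $V^{\bj}$. Weights add under the wedge product, and every $n$-form has weight $w(\br)$. Therefore Remark \ref{rem-weight} shows that $\{\alpha\}\wedge\Theta^{[\bj]}=0$ if $w(\bj)>w(\br-\bk)$. It also shows that
\begin{equation}\label{eq-norm}
\{\alpha\}\wedge\Theta^{[\br-\bk]}=|\alpha_{\bk}|^2\,\nu.
\end{equation}
In particular, $\|\alpha\|_{\bk}$ is finite. We put $\theta_t=\sum_bt^{w_b}\Theta_b$. Then
$$
\lim_{t\to\infty}t^{-w(\br-\bk)}\int_X\{\alpha\}\wedge\theta_t^{[n-k]}=\|\alpha\|^2_{\bk}.
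$$
The same computation applies to $\beta$. Applied to the constant function $1$, it gives $t^{-w(\br)}\int\theta_t^{[n]}\to1$. We apply Lemma \ref{lem-wedge} to $\theta_t$, divide by $t^{w(\br)}$, and let $t\to\infty$. This proves \eqref{eq-product}.
\end{step}
\begin{step}
For a canonical form $s$, we define $|s|^2$ on $X^\circ$ by $\{s\}=|s|^2\nu$. Let $B=\sum_i|s_i|^2$, where the $s_i$ form an $L^2$-orthonormal basis of $H^0(X,\omega_X)$. Then
$$
\int B\,\nu=p_g\quad\text{and}\quad|s|^2(y)\leq B(y)\int_X\{s\}.
$$

We fix $y\in X^\circ$ and orthonormal bases of the spaces $T_{b,y}$. Together they consist of $n$ holomorphic one-forms. Let $I$ be a subset of them with $k_b$ members in $T_{b,y}$, and let $J$ be its complement. The wedge products $\eta_I$ form an orthonormal basis of $T^{\bk}_y$, and $\eta_J\in F_{\br-\bk}$ by Remark \ref{rem-weight}. For $\alpha\in F_{\bk}$, let $\ell_I(\alpha)$ be the coefficient of $\eta_I$ in $\alpha_{\bk}(y)$. By \eqref{eq-product},
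$$
|\ell_I(\alpha)|^2=|\alpha\wedge\eta_J|^2(y)\leq B(y)\,\|\eta_J\|^2_{\br-\bk}\,\|\alpha\|^2_{\bk}.
$$
So the functional $\ell_I$ on $H_{\bk}$ has squared norm at most $B(y)\|\eta_J\|^2_{\br-\bk}$. Since $\sum_J\{\eta_J\}=\bigwedge_b\Phi(P_{b,y})^{[r_b-k_b]}$, formulas \eqref{eq-norm} and \eqref{eq-key} give
$$
\sum_J\|\eta_J\|^2_{\br-\bk}=c(\bk)M_y(\br-\bk)\leq c(\bk)\lambda^{\bk-\br}.
$$
Hence, if $\alpha$ runs over an orthonormal basis of $H_{\bk}$, then
$$
\sum_\alpha|\alpha_{\bk}(y)|^2=\sum_I\sum_\alpha|\ell_I(\alpha)|^2\leq c(\bk)\lambda^{\bk-\br}B(y).
$$
\end{step}
Integrating over $y$, we obtain $\dim H_{\bk}\leq c(\bk)\lambda^{\bk-\br}p_g$.
\end{proof}

\section{The extremal case}\label{sec7}

If $X$ has a balanced flag of rank $n$, then $p_g\geq\lambda^{\br}$ by Theorem \ref{thm-lower}. We now analyze the case of equality.

\begin{thm}\label{thm-extremal}
Assume that $X$ has a balanced flag of rank $n$ with $\lambda_b>1$ for every $b$, and that $p_g=\lambda^{\br}$. Then $X$ is bimeromorphic to a product of curves whose genera are the numbers $\lambda_b$, each repeated $r_b$ times.
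\end{thm}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Steps \ref{s1}, \ref{s2}, and \ref{s3} reduce the problem to the case $r_1=1$. In those steps, we assume $r_1\geq2$ and write $r$, $K_x$, $T_x$, $P_x$ for $r_1$, $K_{1,x}$, $T_{1,x}$, $P_{1,x}$. We put
$$
\theta=\Theta_1/\lambda_1\quad\text{and}\quad\Gamma=\bigwedge_{b\geq2}\Theta_b^{r_b}.
$$
The hypotheses are preserved by blowing up smooth centers. So we may assume that $x\mapsto K_x$ extends to a holomorphic map from $X$ to a Grassmannian. We obtain a vector bundle $E$ of rank $r$ on $X$ with fibers $E_x=V_1/K_x$. The evaluation map $V_1\otimes\mathcal O_X\to\Omega^1_X$ factors through $E$.
\setcounter{step}{0}
\begin{step}[Numerical consequences]\label{s1}
We have $p_g\geq\rank G_{\br}$. So equality holds in \eqref{eq-trace} for $\bk=\br$. By continuity, $M_y(\br)=\lambda^{-\br}$ for every $y\in X^\circ$. Lemma \ref{lem-key} then gives $M_y(j\bu_1)=\lambda_1^{-j}$, that is,
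$$
\int_X\Phi(P_y)^j\wedge\theta^{r-j}\wedge\Gamma=\int_X\theta^r\wedge\Gamma>0\quad\text{for }0\leq j\leq r.
$$
For $0\leq j\leq r-2$, let $Q_j$ be the quadratic form defined by $\Phi(P_y)^j\wedge\theta^{r-2-j}\wedge\Gamma$. Lemma \ref{lem-hodge} (i), with $l=\theta$ and $a=\Phi(P_y)-\theta$, shows that $Q_j(a,\cdot)=0$. The form $Q_0$ is independent of $y$, and
\begin{equation}\label{eq-radical}
Q_0(\Phi(P_y)-\theta,\cdot)=0\quad\text{for every }y\in X^\circ.
\end{equation}
By summing over $j$, we also get
\begin{equation}\label{eq-divisor}
\int_D\Phi(P_y)^{r-1}\wedge\Gamma=\int_D\theta^{r-1}\wedge\Gamma
\end{equation}
for every prime divisor $D$ on $X$.
\end{step}
\begin{step}[A pencil]\label{s2}
We show that for each $y\in X^\circ$ there are linearly independent $\xi,\zeta\in V_1$ with $\xi\in T_y$ and $\xi\wedge\zeta=0$.

Let $R(x,y)\colon T_y\to E_x$ be the restriction of the quotient map $\pi_x\colon V_1\to E_x$. Where it is invertible, we put
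$$
P(x,y)=R(x,y)^{-1}\pi_x\in\End V_1.
$$
This is holomorphic in $x$ and antiholomorphic in $y$, and $P(y,y)=P_y$. We extend $Q_0$ bilinearly over $\mathbb C$. A holomorphic function on a connected open subset of $X\times\overline X$ containing the diagonal is zero if it vanishes on the diagonal. Thus \eqref{eq-radical} implies
\begin{equation}\label{eq-polarized}
Q_0(\Phi(P(x,y))-\theta,\cdot)=0
\end{equation}
whenever $R(x,y)$ is invertible.

The map $x\mapsto K_x$ is not constant because $\dim V_1>r$. So $c_1(E)$ is represented by a nonzero semipositive form $\gamma$, pulled back from the Grassmannian. The forms in $V_1$ are closed and have constant rank $r$ on $X^\circ$. Hence they are locally pulled back from an $r$-dimensional manifold, and so is $\gamma$. It follows that
$$
\int_X\gamma\wedge\theta^{r-1}\wedge\Gamma>0.
$$
We fix $y$. The zero divisor of $\det R(\cdot,y)$ has class $c_1(E)$. So it has a component $D$ for which the two sides of \eqref{eq-divisor} are positive. Then $\Phi(P_y)^{r-1}\neq0$ at some $x_0\in D$. Therefore $R(x_0,y)$ has rank exactly $r-1$.

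We choose a basis of $T_y$ and a frame of $E$ near $x_0$. As $x\to x_0$, the endomorphism $\det R(x,y)\cdot P(x,y)$ tends to $Z=\operatorname{adj}R(x_0,y)\circ\pi_{x_0}$. This limit has rank one, has image in $T_y$, and vanishes on $T_y$. So $Z=\langle\,\cdot\,,\zeta\rangle\xi$ with $0\neq\xi\in T_y$ and $0\neq\zeta\in T_y^\perp$. We have $\Phi(Z)=\sqrt{-1}\,\xi\wedge\overline\zeta$, and \eqref{eq-polarized} gives $Q_0(\Phi(Z),\cdot)=0$. Pairing with $\sqrt{-1}\,\zeta\wedge\overline\xi$, we obtain
$$
\int_X\{\xi\wedge\zeta\}\wedge\theta^{r-2}\wedge\Gamma=0.
$$
The integrand is nonnegative, and it is positive at every point of $X^\circ$ where $\xi\wedge\zeta\neq0$. Hence $\xi\wedge\zeta=0$.
\end{step}
\begin{step}[Splitting the first piece]\label{s3}
By Theorem \ref{thm-fibrations} (i), the forms $\xi$ and $\zeta$ lie in $U=V_1\cap f^*H^0(C,\omega_C)$ for a fibration $f\colon X\to C$ onto a curve. The space $U$ is determined by the subspace $f^*H^1(C,\mathbb Q)$ of $H^1(X,\mathbb Q)$, so there are only countably many possibilities for it. For each $U$, the condition $T_y\cap U\neq0$ defines a closed analytic set of points $y$. By Baire's theorem, a single $U$ satisfies it for all $y\in X^\circ$.

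Since $\rk U=1$, we get $U=(U\cap T_y)\oplus(U\cap K_y)$. Thus every $P_y$ preserves $U$ and $U^\perp$, and has ranks $1$ and $r-1$ on them. We replace $V_1$ with the two pieces $U$ and $U^\perp$. The form $\nu$ does not change, and the new projections are the restrictions of $P_y$. So the new flag is balanced, and both new pieces have the same number $\lambda_1$. From now on, we may assume that $r_1=1$.
\end{step}
\begin{step}[Passing to the fibers]
We have $\dim V_1=\lambda_1\geq2$. By Theorem \ref{thm-fibrations} (i), $V_1$ is pulled back by a fibration $f\colon X\to C$ onto a curve of genus $g\geq\lambda_1$. Let $F$ be a general fiber.

For $x\in F\cap X^\circ$, the line $S_{1,x}$ is the conormal line of $F$. So the projections $P_{b,x}$ with $b\geq2$ are the same on $F$ as on $X$. By Lemma \ref{lem-pointwise}, the balancing condition is expressed by intersection numbers. Since the class of $\Theta_1$ is a positive multiple of $[F]$, the average of $P_{b,x}$ over $F$ with respect to $\bigwedge_{c\geq2}\Theta_c^{[r_c]}$ is $\Id/\lambda_b$. In particular, no nonzero element of $V_b$ lies in $K_{b,x}$ for all $x\in F\cap X^\circ$. Hence $V'=V_2\oplus\cdots\oplus V_m$ injects into $H^0(F,\Omega^1_F)$. After rescaling, it gives a balanced flag of rank $n-1$ on $F$.

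Let $N$ be the rank of $\bigwedge^{n-1}V'\to H^0(F,\omega_F)$. By Theorem \ref{thm-lower},
$$
p_g(F)\geq N\geq\lambda^{\br}/\lambda_1.
$$
Let $\beta$ be a holomorphic $(n-1)$-form on $X$ and let $s$ be a local section of $f_*\omega_X$. The current $f_*(s\wedge\overline\beta)$ has type $(1,0)$ and is $\overline\partial$-closed, so it is a holomorphic one-form. Thus $\beta$ defines a homomorphism $f_*\omega_X\to\omega_C$. By testing it on $s=f^*dt\wedge\beta$, where $t$ is a local coordinate on $C$, we see that it is nonzero if $\beta|_F\neq0$. Serre duality now gives $h^1(C,f_*\omega_X)\geq N$. By Riemann--Roch and Theorem \ref{thm-fibrations} (ii),
$$
\lambda^{\br}=p_g(X)\geq(g-1)\,p_g(F)+N\geq gN\geq\lambda^{\br}.
$$
Therefore $g=\lambda_1$ and $p_g(F)=\lambda^{\br}/\lambda_1$. By induction, $F$ is bimeromorphic to a product $C_2\times\cdots\times C_n$ of curves with the required genera. In particular, $q(F)=\dim V'$. So $H^1(X,\mathbb Q)\to H^1(F,\mathbb Q)$ is surjective.
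\end{step}
\begin{step}[The product structure]
Let $\Lambda_i\subset H^1(X,\mathbb Q)$ be the inverse image of $H^1(C_i,\mathbb Q)$. It is a Hodge substructure of dimension at least $2g+2g(C_i)$. There are countably many rational subspaces, so uncountably many fibers $F$ give the same $\Lambda_2,\ldots,\Lambda_n$. We consider only these fibers.

Let $a_i\colon X\to A_i$ be the map to the quotient of the Albanese torus defined by $\Lambda_i$. On $F$, it is the composite of $F\to C_i$ and a finite map. So the image of $(f,a_i)\colon X\to C\times A_i$ is a surface. Let $Y_i$ be a resolution of the surface given by the Stein factorization of this map. With finitely many exceptions, the fiber of $Y_i\to C$ corresponding to $F$ is $C_i$. The surface $Y_i$ is projective, because it is fibered in curves of genus at least two and a surface of algebraic dimension one has only elliptic fibrations (see \cite[Chapter VI]{bhpv}). Moreover,
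$$
q(Y_i)\geq\dim A_i\geq g+g(C_i).
$$
By Theorem \ref{thm-fibrations} (iii), $Y_i$ is birational over $C$ to $C\times C_i$.
\end{step}
We obtain a meromorphic map $X\dashrightarrow C\times C_2\times\cdots\times C_n$ over $C$. It is bimeromorphic on infinitely many fibers, so it is bimeromorphic.
\end{proof}

The assumption $\lambda_b>1$ cannot be dropped.

\begin{ex}
Let $C$ be a ramified double cover of an elliptic curve and let $E$ be an elliptic curve. Let $X$ be the quotient of $C\times E$ by the product of the covering involution and a translation of order two. Then $X$ has maximal Albanese dimension, $q=2$, and $p_g=1=\mu_1\mu_2$. A product of two curves with $p_g=1$ is an abelian surface, whereas $X$ has Kodaira dimension one.
\end{ex}

\section{Proof of the main theorems and applications}\label{sec8}

Let $V\subset H^0(X,\Omega^1_X)$ be a nonzero subspace with slopes $\mu=(\mu_1,\ldots,\mu_d)$. By Lemmas \ref{lem-chain} and \ref{lem-balanced}, it carries a balanced flag with
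$$
\prod_b(1+\lambda_bt)^{r_b}=\prod_i(1+\mu_it),\quad\text{that is,}\quad\sum_{|\bk|=k}c(\bk)\lambda^{\bk}=e_k(\mu).
$$

\begin{proof}[Proof of Theorems \ref{main-lower}, \ref{main-upper}, and \ref{main-extremal}]
We take $V=H^0(X,\Omega^1_X)$ and apply Theorems \ref{thm-lower}, \ref{thm-upper}, and \ref{thm-extremal}. The slopes and the numbers $h^{k,0}$ are bimeromorphic invariants. So the remaining implication of Theorem \ref{main-extremal} follows from Example \ref{ex-product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-chi}]
We write $p_g=(1+\delta)e_n(\mu)$. By Theorems \ref{main-lower} and \ref{main-upper}, we have $\delta\geq0$ and
$$
e_k(\mu)\leq h^{k,0}\leq(1+\delta)e_k(\mu).
$$
In $\chi(\omega_X)=\sum_j(-1)^jh^{n-j,0}$, we use the upper bound for odd $j$ and the lower bound for even $j\geq2$. This gives
\begin{equation}\label{eq-chi}
\chi(\omega_X)\geq\prod_i(\mu_i-1)+\delta\,e_n(\mu)\Bigl(1-\sum_{j\text{ odd}}e_j(\mu_1^{-1},\ldots,\mu_n^{-1})\Bigr).
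\end{equation}
We put $\sigma=\sum1/\mu_i$. Then $e_j(\mu_1^{-1},\ldots,\mu_n^{-1})\leq\sigma^j/j!$. So the sum over odd $j$ is at most $\sinh(7/8)<1$, and the inequality follows.

If equality holds, then $\delta=0$. Since $\sigma<1$, we have $\mu_n>1$, and Theorem \ref{main-extremal} applies. The converse is Example \ref{ex-product}.
\end{proof}

\begin{rem}\label{rem-low}
We always have $h^{0,0}=e_0(\mu)$ and $h^{1,0}=e_1(\mu)$ for the slopes of $X$. So the terms with $j\geq n-1$ can be omitted from the sum in \eqref{eq-chi}. Hence $\chi(\omega_X)\geq\prod(\mu_i-1)$ holds for all slopes when $n=2$, and for $\sigma\leq1$ when $n=3$ or $4$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{main-cor}]
The Stein factorization of the Albanese map is not an irregular fibration, so $X$ has maximal Albanese dimension. Suppose that a subspace $W$ satisfies $\rk W<\dim W$ and $\rk W<n$. A minimal $U\subset W$ with $\rk U<\dim U$ satisfies the hypothesis of Theorem \ref{thm-fibrations} (i), and it gives an irregular fibration. So there is no such $W$, and all the slopes equal $q/n$.

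The bounds for $h^{k,0}$ and $p_g$ follow from Theorems \ref{main-lower} and \ref{main-extremal}. Since $\sigma=n^2/q$, Theorem \ref{main-chi} and Remark \ref{rem-low} give the bound for $\chi(\omega_X)$, except when $n=3$ and $q\leq8$. In that case, Theorem \ref{thm-known} gives $\chi(\omega_X)\geq q-3\geq(q/3-1)^3$.
\end{proof}

The inequalities of Theorems \ref{main-lower}, \ref{main-upper}, and \ref{main-chi} hold, with the same proofs, for the slopes of any subspace $V$ of the appropriate rank. We finish with an application of this observation.

\begin{cor}
Let $A$ be a simple complex torus of dimension $g$. Let $a\colon X\to A$ be generically finite onto its image, where $n=\dim X\geq 1$. Then
$$
h^{k,0}\geq\binom nk\left(\frac gn\right)^k
$$
for every $k$. If $7g\geq8n^2$, then $\chi(\omega_X)\geq(g/n-1)^n$.
\end{cor}

\begin{proof}
Since $A$ is simple, no nonzero holomorphic one-form on $A$ restricts to zero on a subvariety of positive dimension. So $V=a^*H^0(A,\Omega^1_A)$ has dimension $g$ and rank $n$. Suppose that $W\subset V$ satisfies $\rk W<\dim W$ and $\rk W<n$. As in the previous proof, some nonzero form in $W$ restricts to zero on the general fiber of an irregular fibration. The image of this fiber in $A$ has positive dimension, which is impossible. Hence all the slopes of $V$ equal $g/n$, and the assertions follow.
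\end{proof}

\end{document}
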